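\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{porism}[theorem]{Porism}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{chunk}[theorem]{}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\hh}{\operatorname{H}}
\newcommand{\DD}{\operatorname{D}}
\newcommand{\RHom}{\mathsf{R}\mathrm{Hom}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\BAR}{\operatorname{Bar}}
\newcommand{\ctg}{\operatorname{cot}}
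\newcommand{\fib}{\operatorname{fib}}
\newcommand{\length}{\operatorname{length}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\lotimes}{\otimes^{\mathsf{L}}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Rigidity of cotangent homology and a conjecture of Herzog}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  Let $Q\to R$ be a homomorphism of commutative noetherian rings that
  is locally of finite flat dimension. We prove that if its cotangent
  complex has bounded homology, then it is locally complete
  intersection. This settles a conjecture of Herzog in all
  characteristics. It strengthens Avramov's solution of Quillen's
  conjecture, where the cotangent complex is assumed to have finite
  flat dimension. More precisely, at a prime where the map is not
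  complete intersection, Andr\'e--Quillen homology and cohomology with
  coefficients in any nonzero finitely generated module are
  exponentially large in infinitely many degrees. The proof rests on a
  criterion for nonvanishing of Ext and Tor that involves only the
  growth of Betti numbers.
\end{abstract}

\maketitle

\section{Introduction}
\noindent
Homological dimensions over a commutative noetherian ring are measured
with residue fields. With these coefficients Ext and Tor are rigid: a
single vanishing in a high enough degree forces vanishing in all
higher degrees; see Christensen, Iyengar, and Marley \cite{CIM} and
Christensen, Ferraro, and Thompson \cite{CFT}. Other coefficients
usually carry far less information. With coefficients in the ring
itself, eventual vanishing of Tor says only that a complex has bounded
homology. We show that for the cotangent complex no information is
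lost in this way: eventual vanishing against any nonzero finitely
generated module over a local ring is as strong as eventual vanishing
against the residue field.

Let $\varphi\colon Q\to R$ be a homomorphism of commutative noetherian
rings and $L_\varphi$ its cotangent complex. The Andr\'e--Quillen
(co)homology with coefficients in an $R$-module $N$ is
\[
  \DD_n(R/Q;N)=\Tor^R_n(L_\varphi,N)\quad\text{and}\quad
  \DD^n(R/Q;N)=\Ext_R^n(L_\varphi,N)\,.
\]
Assume that $\varphi$ is locally of finite flat dimension, which is
automatic if $Q$ is regular. Quillen \cite{Qui} conjectured, and
Avramov \cite{Avr99} proved, that $\varphi$ is locally complete
intersection if the functors $\DD_n(R/Q;-)$ vanish for $n\gg0$. A
conjecture that goes back to Herzog \cite{Her} predicts that vanishing
of the modules $\DD_n(R/Q;R)=\hh_n(L_\varphi)$ is already enough. It is
the case $N=R$ of the following theorem, proved in
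Section~\ref{sec:main}.

\begin{theorem*}
  Let $\varphi\colon Q\to R$ be locally of finite flat dimension and
  $N$ a finitely generated $R$-module with $\Supp N=\Spec R$. If
  $\DD_n(R/Q;N)=0$ holds for $n\gg0$, then $\varphi$ is locally
  complete intersection, so that $\DD_n(R/Q;-)=0$ holds for all
  $n\ge2$. For $\varphi$ essentially of finite type, the same
  conclusion follows from $\DD^n(R/Q;N)=0$ for $n\gg0$.
\end{theorem*}

\noindent
To our knowledge, Herzog's conjecture was previously available only in
special cases, chiefly for graded algebras over a field of
characteristic zero, by Avramov and Herzog \cite{AH}, and for algebras
in the linkage class of a complete intersection, by Ulrich
\cite{Ulr}. The rigidity theorems of Briggs \cite{Bri} and of Briggs
and Iyengar \cite{BI} strengthen Avramov's theorem in another
direction. They assume finite flat dimension of a cotangent module, or
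vanishing of one functor $\DD_n(R/Q;-)$ on all modules.

Our proof is quantitative. For a local homomorphism that is not
complete intersection, Theorem~\ref{thm:local} bounds the lengths of
$\DD_n(R/Q;N)$ and $\DD^n(R/Q;N)$ from below by $\rho^n/n^s$ in
infinitely many degrees, where $\rho>1$. If $Q$ is regular, then $\rho$
is the exponential growth rate of the Betti numbers of the residue
field of $R$. These bounds come from a statement about arbitrary
complexes, proved in Section~\ref{sec:tor}:

\begin{theorem*}
  Let $(R,\m,k)$ be a local ring and $M$ an $R$-complex with $\hh_n(M)$
  finitely generated for all $n$ and zero for $n<0$. Assume that
  $P(x)=\sum_n\rank_k\Tor^R_n(M,k)x^n$ converges on an interval $[0,r)$
  and satisfies
  \[
    P(x)\to\infty\quad\text{and}\quad (r-x)P(x)\to0\qquad\text{as }x\to r\,.
  \]
  For every finitely generated $R$-module $N\ne0$, each of the modules
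  $\Tor^R_n(M,N)$ and $\Ext_R^n(M,N)$ is nonzero for infinitely many $n$.
\end{theorem*}

The idea is that averages of high syzygies are almost Tor-independent
of any complex that grows more slowly. A counterexample $M$ would let
one enlarge, without end, a family of almost Tor-independent
complexes. For families of modules that are exactly Tor-independent,
bounds on the size are due to Gerko \cite{Ger} and to Altmann and
Sather-Wagstaff \cite{AS}. Our argument replaces the use of Hilbert
series in the graded case, as in \cite{AH} and in recent work of
Kimura \cite{Kim} on growth of Betti numbers.

In characteristic zero, the estimate in Section~\ref{sec:fiber} shows
that the Poincar\'e series of $L_\varphi$ grows like
$-\log(r-x)$, so the criterion applies. In positive and mixed
characteristic there are additional classes in $\DD^*(R/Q;k)$. We
prove in Section~\ref{sec:cot} that all but a logarithmic amount of
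them lift to the Koszul complex, and are therefore visible with any
coefficients. That argument is modeled on unstable Adams resolutions,
which Goerss \cite{Goe} studied for simplicial algebras, and on
Gottlieb's evaluation subgroups \cite{Got}.
\begin{equation*}
  \ast \ \ \ast \ \ \ast
\end{equation*}
Throughout, $Q$ and $R$ are commutative noetherian rings. Complexes are
indexed homologically, $\Sigma$ is the shift, and lengths are allowed to
be infinite.

\begin{chunk}
  \label{series}
  A \emph{series} is a formal power series $U=\sum_{n\ge0}U_nt^n$ with
  nonnegative real coefficients. Limits of series and inequalities
  $U\preccurlyeq V$ are understood coefficientwise. For an integer
  $a\ge0$, and a real number $x>0$ with $U(x)<\infty$, set
  \[
    S^aU=\sum_{n\ge0}U_{a+n}t^n\qquad\text{and}\qquad
    U^{(x)}=\sum_{a\ge0}x^aS^aU\,.
  \]
  The coefficient of $t^n$ in $U^{(x)}$ is
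  $x^{-n}(U(x)-\sum_{i<n}U_ix^i)$. Hence, if $x_\nu\to r>0$ and
  $U(x_\nu)\to\infty$, then $U^{(x_\nu)}/U(x_\nu)$ converges to
  $1/(1-t/r)$.
\end{chunk}

\begin{chunk}
  \label{test}
  Let $(R,\m,k)$ be local of embedding dimension $e$. Let $K$ be the
  Koszul complex on a minimal generating set of $\m$, and write
  $(-)^\vee$ for the Matlis dual. For a finitely generated module
  $N\ne0$, the complexes $K\otimes_RN$ and $(K\otimes_RN)^\vee$ have
  nonzero homology of finite length. For every $R$-complex $M$ one has
  \begin{align*}
    \length\hh_n(M\lotimes_R(K\otimes_RN))
      &\le 2^e\sum_{i=0}^e\length\Tor^R_{n-i}(M,N)\,,\\
    \length\hh_n(M\lotimes_R(K\otimes_RN)^\vee)
      &\le 2^e\sum_{i=0}^e\length\Ext_R^{n+i}(M,N)\,.
  \end{align*}
  Both follow by filtering $K$ by degree. For the second one, use that
  the Matlis dual of $M\lotimes_R(K\otimes_RN)^\vee$ is
  $K\otimes_R\RHom_R(M,N)$. Shift the two complexes so that their
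  homology starts in degree $0$, and truncate them softly there. We
  call the results the \emph{test complexes} of $N$.
\end{chunk}

The next two paragraphs collect what we need about local homomorphisms.

\begin{chunk}
  \label{cohen}
  Let $\varphi\colon Q\to(R,\m,k)$ be a local homomorphism. By
  \cite{AFH} it has a Cohen factorization
  $Q\to Q'\xrightarrow{\varphi'}\widehat R$. Here $Q'$ is complete local
  and flat over $Q$ with regular closed fiber, and $\varphi'$ is
  surjective. If $\varphi$ has finite flat dimension, then so has
  $\varphi'$. Following \cite{Avr99}, one calls $\varphi$
  \emph{complete intersection at $\m$} if the kernel of $\varphi'$ is
  generated by a regular sequence. A homomorphism of noetherian rings
  is \emph{locally complete intersection} if it has this property at
  every prime of the target. This is equivalent to
  $\DD_n(R/Q;-)=0$ for all $n\ge2$; see \cite[Section~1]{Avr99}.
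\end{chunk}

\begin{chunk}
  \label{fiber}
  Let $\varphi\colon Q\to(R,\m,k)$ be a surjective local
  homomorphism. Its homotopy fiber is $F=R\lotimes_Qk$, and we set
  \[
    P_\varphi=\sum_{n\ge0}\rank_k\Tor^F_n(k,k)\,t^n
    \qquad\text{and}\qquad
    D_\varphi=\sum_{n\ge0}\rank_k\DD_n(R/Q;k)\,t^n\,.
  \]
  One may view $F$ as a simplicial $k$-algebra or, by passing to
  normalized chains, as a commutative DG $k$-algebra; the series
  $P_\varphi$ is the same.

  Assume that $\varphi$ has finite flat dimension and is not complete
  intersection. By \cite[Section~3]{Avr99}, the deviations of $\varphi$
  then satisfy $\limsup_n\varepsilon_n(\varphi)^{1/n}>1$. For $n\ge3$ they
  count the divided power generators of $\Tor^F(k,k)$ in degree $n$.
  Thus the radius of convergence of $P_\varphi$ is less than $1$. If $Q$ is
  regular, then $F$ is a Koszul complex, and this radius equals that of
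  the Poincar\'e series of $k$ over $R$; see \cite[Chapter~7]{Avr98}.
\end{chunk}

\section{Nonvanishing of Ext and Tor}
\label{sec:tor}
\noindent
The goal of this section is Theorem~\ref{thm:log}, which bounds the
homology of a minimal complex from below in terms of its ranks. We work
over a DG ring, because the lemmas are applied to a homotopy fiber in
the next section.

\begin{chunk}
  \label{setup}
  Let $A$ be a commutative DG ring with $A_i=0$ for $i<0$, such that
  $\hh_0(A)$ is local with residue field $k$. Fix a DG $A$-module $W$
  with $W_i=0$ for $i<0$, with $\hh_0(W)\ne0$, and with $\hh(W)$ of
  finite length $\lambda$. Set $c=\sup\{i\mid\hh_i(W)\ne0\}$. In this
  section tensor products are taken over $A$.

  We call a DG $A$-module $X$ \emph{minimal} if $k\otimes X$ has zero
  differential and the underlying graded module has a basis that is
  concentrated in nonnegative degrees and finite in each degree. Let
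  $\beta_n(X)$ be the number of basis elements of degree $n$, and set
  $h_n(X)=\length\hh_n(W\otimes X)$. The corresponding series are
  denoted $\beta(X)$ and $h(X)$.

  The basis elements of degree less than $a$ span a DG submodule
  $X_{<a}$, and we set $S^aX=\Sigma^{-a}(X/X_{<a})$. If $X$ and $Y$ are
  minimal, then so are $S^aX$ and $X\otimes Y$, and one has
  $\beta(S^aX)=S^a\beta(X)$ and $\beta(X\otimes Y)=\beta(X)\beta(Y)$.
\end{chunk}

\begin{lemma}
  \label{lem:ineq}
  For minimal DG modules $X$ and $Y$ and integers $a,n\ge0$ one has:
  \begin{enumerate}
  \item[(a)] $h(X\otimes Y)\preccurlyeq h(X)\beta(Y)$. In particular,
    $h(Y)\preccurlyeq h(A)\beta(Y)$.
  \item[(b)] $h_n(S^aX\otimes Y)\le h_{a+n}(X\otimes Y)
    +\sum_{p<a}\beta_p(X)h_{a+n-1-p}(Y)$. In particular,
    $h_n(S^aX)\le h_{a+n}(X)$ for $n>c$.
  \item[(c)] $\beta_n(X)\le h_n(X)+\lambda\sum_{i=1}^{c+1}\beta_{n-i}(X)$.
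  \end{enumerate}
\end{lemma}

\begin{proof}
  (a): Filter $W\otimes X\otimes Y$ by the submodules
  $W\otimes X\otimes Y_{<p}$. The filtration is finite in each degree,
  and its subquotients are the modules
  $\Sigma^p(W\otimes X)^{\beta_p(Y)}$.

  (b): Tensor the sequence $0\to X_{<a}\to X\to\Sigma^aS^aX\to0$, which
  splits as a sequence of graded modules, with $W\otimes Y$. This gives
  \[
    h_n(S^aX\otimes Y)\le h_{a+n}(X\otimes Y)+h_{a+n-1}(X_{<a}\otimes Y)\,,
  \]
  and (a) bounds the last term. For the special case take $Y=A$ and
  note that $a+n-1-p\ge n$ holds for $p<a$.

  (c): A surjection $\hh_0(W)\to k$ defines a surjective morphism
  $W\to k$. The homology of its kernel $W'$ lies in degrees
  $0,\ldots,c$ and has length less than $\lambda$. Apply (a), with $W'$
  in place of $W$, to the last term of the exact sequence
  \[
    \hh_n(W\otimes X)\longrightarrow\hh_n(k\otimes X)
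    \longrightarrow\hh_{n-1}(W'\otimes X)\,.\qedhere
  \]
\end{proof}

\begin{chunk}
  \label{admissible}
  A pair of series $(U,H)$ is called \emph{admissible} if there are
  minimal DG modules $X^\mu$ and positive integers $w_\mu$, for
  $\mu\in\mathbb N$, with
  \[
    \lim_{\mu\to\infty}\frac{\beta(X^\mu)}{w_\mu}=U\qquad\text{and}\qquad
    \limsup_{\mu\to\infty}\frac{h_n(X^\mu)}{w_\mu}\le H_n
    \ \text{ for all }n>c\,.
  \]
  For example, $(\beta(X),h(X))$ is admissible for every minimal $X$, and
  $X=A$ shows that $(1,0)$ is admissible. There are three closure
  properties.
  \begin{enumerate}
  \item If $(U^\nu,H^\nu)$ are admissible pairs with $U^\nu\to U$ and
    $\limsup_\nu H^\nu_n\le H_n$ for $n>c$, then $(U,H)$ is
    admissible. This is a diagonal argument.
  \item Linear combinations of admissible pairs with nonnegative real
    coefficients are admissible, and this includes infinite
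    combinations that converge. For finite rational combinations, take
    direct sums and a common denominator; the general case follows
    from (1).
  \item If $(U,H)$ is admissible, then so is $(S^aU,S^aH)$, by
    Lemma~\ref{lem:ineq}(b).
  \end{enumerate}

  Now fix a real number $r>0$ and set $T=1/(1-t/r)$. If $(U,0)$ is
  admissible, then Lemma~\ref{lem:ineq}(c) yields
  $U_{c+1}\le\lambda(U_0+\cdots+U_c)$. The coefficient of $t^i$ in $T^j$
  is a polynomial in $j$ of degree $i$ with positive leading
  coefficient, so this inequality fails for $U=T^j$ with $j\gg0$. Thus
  there is an integer
  \[
    d(r)=\max\{j\ge0\mid (T^j,0)\text{ is admissible}\}\,.
  \]
  Finally, for a series $H$ with $H(r)<\infty$ we set $JH=rH^{(r)}$.
\end{chunk}

\begin{lemma}
  \label{lem:product}
  Let $(V,0)$ and $(U,H)$ be admissible pairs such that $U$ and $V$
  converge on $[0,r)$ and $H(r)<\infty$. If there is a sequence
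  $x_\nu\to r$ in $(0,r)$ with
  \[
    V(x_\nu)\to\infty\qquad\text{and}\qquad U(x_\nu)/V(x_\nu)\to0\,,
  \]
  then the pair $(TU,JH)$ is admissible.
\end{lemma}

\begin{proof}
  Choose $X^\mu,w_\mu$ for $(V,0)$ and $Y^\mu,w'_\mu$ for $(U,H)$ as in
  \ref{admissible}, and set $\alpha=h(A)V$. The numbers
  $h_i(X^\mu)/w_\mu$ tend to $0$ for $i>c$, and for $i\le c$ their upper
  limit is at most $\alpha_i$ by Lemma~\ref{lem:ineq}(a).

  Fix $a\ge0$. Apply part (b), and then part (a), of
  Lemma~\ref{lem:ineq} to $S^aX^\mu\otimes Y^\mu$, and divide by
  $w_\mu w'_\mu$. This shows that $((S^aV)U,G^a)$ is admissible, where
  $G^a_n=0$ for $n\le c$ and
  \[
    G^a_n=\sum_{i=0}^c\alpha_iU_{a+n-i}+\sum_{p<a}V_pH_{a+n-1-p}
    \qquad\text{for }n>c\,.
  \]
  For $0<x<r$ and $n>c$, the substitution $j=a-1-p$ gives
  \begin{align*}
    \sum_{a\ge0}\frac{x^aG^a_n}{V(x)}
    &\le\frac{U(x)}{V(x)}\sum_{i=0}^c\alpha_ix^{i-n}
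      +\sum_{j\ge0}x^{j+1}H_{n+j}\\
    &\le\frac{U(x)}{V(x)}\sum_{i=0}^c\alpha_ix^{i-n}+(JH)_n\,.
  \end{align*}
  Hence the sum of the pairs $((S^aV)U,G^a)$ with weights $x^a/V(x)$
  converges, and it is admissible. Its first entry is
  $V^{(x)}U/V(x)$, which by \ref{series} tends to $TU$ along the
  sequence $x_\nu$. The claim follows from \ref{admissible}(1).
\end{proof}

\begin{theorem}
  \label{thm:log}
  Let $X$ be a minimal DG $A$-module and $r>0$ a real number. Assume
  that $P=\beta(X)$ converges on $[0,r)$ and satisfies
  \[
    P(x)\to\infty\quad\text{and}\quad(r-x)P(x)\to0\qquad\text{as }x\to r\,.
  \]
  With $d=d(r)$ one then has $\sum_{n\ge1}n^d\,h_n(X)\,r^n=\infty$.
\end{theorem}

\begin{proof}
  Set $H=h(X)$ and assume that the sum is finite. For $1\le j\le d+1$
  the numbers
  \[
    (J^jH)_n=r^j\sum_{m\ge0}\binom{m+j-1}{j-1}r^mH_{n+m}
  \]
  are then finite. In particular, for $0\le j\le d$ the value
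  $(J^jH)(r)=(J^{j+1}H)_0/r$ is finite. Note also that $J$ commutes
  with $S^a$.

  Fix $a\ge0$. We show by induction that $(T^jS^aP,\,J^jS^aH)$ is
  admissible for $0\le j\le d$. For $j=0$ this holds by
  \ref{admissible}(3). Assume it for some $j<d$. Then $d\ge1$, so
  $T^d(x)\to\infty$ as $x\to r$, and one has
  \[
    \frac{T^j(x)\,(S^aP)(x)}{T^d(x)}\le(1-x/r)\,x^{-a}P(x)\longrightarrow0\,.
  \]
  Lemma~\ref{lem:product} with $V=T^d$ completes the induction step.

  Now add up the pairs $(T^dS^aP,\,J^dS^aH)$ with weights $x^a/P(x)$,
  where $0<x<r$. Since $\sum_ax^aJ^dS^aH\preccurlyeq r^{-1}J^{d+1}H$
  holds, the pair
  \[
    \left(T^d\,\frac{P^{(x)}}{P(x)}\,,\ \frac{J^{d+1}H}{rP(x)}\right)
  \]
  is admissible. By \ref{series} it converges to $(T^{d+1},0)$ as
  $x\to r$. This contradicts the maximality of $d$.
\end{proof}

\begin{corollary}
  \label{cor:log}
  Let $(R,\m,k)$ be a local ring and $M$ an $R$-complex with $\hh_n(M)$
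  finitely generated for all $n$ and zero for $n<0$. Assume that the
  series $P=\sum_n\rank_k\Tor^R_n(M,k)t^n$ satisfies the hypotheses of
  Theorem~\ref{thm:log}. For every finitely generated $R$-module
  $N\ne0$ there is an integer $s$ such that each of the inequalities
  \[
    \length\Tor^R_n(M,N)\ge r^{-n}n^{-s}\qquad\text{and}\qquad
    \length\Ext_R^n(M,N)\ge r^{-n}n^{-s}
  \]
  holds for infinitely many $n$.
\end{corollary}

\begin{proof}
  Set $A=R$, let $X$ be a minimal free resolution of $M$, and let $W$ be
  the test complex of $N$ that corresponds to the inequality in
  question. Let $s\ge d(r)+2$. If the inequality fails for $n\gg0$, then
  \ref{test} yields $h_n(X)=O(r^{-n}n^{-s})$, contrary to
  Theorem~\ref{thm:log}.
\end{proof}

\section{The Poincar\'e series of the fiber}
\label{sec:fiber}
\noindent
We need two facts about the series $P_\varphi$ near its radius of
convergence. The first is an analogue of a result of Anick \cite{Ani}
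on Hilbert series, and the second follows from Lemma~\ref{lem:product}.

\begin{proposition}
  \label{prp:fiber}
  Let $\varphi\colon Q\to(R,\m,k)$ be a surjective local homomorphism of
  finite flat dimension that is not complete intersection, and let $r$
  be the radius of convergence of $P_\varphi$. One has $0<r<1$, and
  as $x\to r$ one has
  \[
    P_\varphi(x)\to\infty\qquad\text{and}\qquad
    \log P_\varphi(x)=O\left(\log\frac1{r-x}\right).
  \]
\end{proposition}

\begin{proof}
  In \ref{setup} let $A$ be the DG algebra $F$ from \ref{fiber}. It has
  $\hh_0(A)=k$, and $\hh(A)=\Tor^Q(R,k)$ has finite rank, so we may take
  $W=A$. Let $X$ be a minimal semifree resolution of $k$ over $A$ and
  set $P=P_\varphi$. One has $\beta(X)=P$ and $h(X)=1$.
  Lemma~\ref{lem:ineq}(c) gives $r>0$, and $r<1$ holds by \ref{fiber}.

  Let $a\ge1$. By parts (a) and (b) of Lemma~\ref{lem:ineq}, the series
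  $h(S^aX)$ is a polynomial of degree at most $c$ whose coefficients are
  at most $\lambda(P_a+\cdots+P_{a+c})$. As $X$ resolves $k$, one has
  $S^aP=h(S^aX\otimes X)\preccurlyeq h(S^aX)P$. With $q_a=t^ah(S^aX)$
  this gives $P\preccurlyeq\beta(X_{<a})+q_aP$, and iteration yields
  \[
    P\preccurlyeq\beta(X_{<a})/(1-q_a)\,.
  \]
  If $P(r)$ were finite, then $q_a(r)$ would tend to $0$ as
  $a\to\infty$. For large $a$ there would be an $x>r$ with $q_a(x)<1$,
  and $P$ would converge at $x$. This is impossible, so
  $P(x)\to\infty$ as $x\to r$.

  Set $d=d(r)$. If $P(x)/T^d(x)$ were unbounded on $(0,r)$, then
  Lemma~\ref{lem:product} would apply to the admissible pairs $(P,0)$ and
  $(T^d,0)$, and $(T^{d+1},0)$ would be admissible. Thus one has
  $P(x)=O((r-x)^{-d})$, which proves the last claim.
\end{proof}

\section{Betti numbers of the cotangent complex}
\label{sec:cot}
\noindent
In residual characteristic zero, the coefficients of $D_\varphi$ are the
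deviations of $\varphi$, up to a shift. In positive residual
characteristic this can fail; see Andr\'e \cite{And}.
Proposition~\ref{prp:cot} is a substitute that holds in every
characteristic.

\begin{chunk}
  \label{simplicial}
  In this section we work in the $\infty$-category of simplicial
  commutative rings. Tensor products and symmetric algebras are
  derived, and fibers are homotopy fibers. We write $\hh_n$ for the
  homotopy groups of rings and modules and reserve $\pi_n$ for spaces.

  Let $k$ be a field and $\mathcal C$ the pointed $\infty$-category of
  augmented simplicial commutative $k$-algebras. For $B$ in
  $\mathcal C$ let $\overline B$ be the augmentation ideal, and set
  \[
    \ctg B=L_{B/k}\otimes_Bk\qquad\text{and}\qquad\BAR B=k\otimes_Bk\,.
  \]
  The functor $\ctg$ is left adjoint to the formation of trivial
  square-zero extensions of $k$. Hence it preserves pushouts, it takes
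  $\Sym E$ to $E$, and $\pi_0\Map_{\mathcal C}(B,k\oplus\Sigma^nk)$ is the
  dual of $\hh_n(\ctg B)$. The functor $\BAR$ is the suspension in
  $\mathcal C$, so one has
  \begin{gather*}
    \Map_{\mathcal C}(\BAR B,-)\simeq\Omega\Map_{\mathcal C}(B,-)\,,\\
    \ctg\BAR B\simeq\Sigma\ctg B\,,\qquad \BAR\Sym E\simeq\Sym\Sigma E\,.
  \end{gather*}

  We call $B$ \emph{connected} if $\hh_0(B)=k$ and each $\hh_n(B)$ has
  finite rank. In that case $\BAR B$ is connected as well, by the
  spectral sequence
  \begin{equation}
    \label{eq:bar}
    \Tor^{\hh(B)}(k,k)\Longrightarrow\hh(\BAR B)\,.
  \end{equation}
  Fix a real number $0<x<1$. For a graded vector space $E$ and a
  connected algebra $B$ set
  \[
    E(x)=\sum_n(\rank_kE_n)x^n\qquad\text{and}\qquad
    \|B\|=\log\hh(B)(x)\,;
  \]
  these numbers may be infinite. Finally set
  \[
    \theta_m=\frac{1+x^m}{1-x^{m+1}}\qquad\text{and}\qquad
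    \Theta=\Theta(x)=\prod_{m\ge1}\theta_m\,.
  \]
  The product converges and is an increasing function of $x$.
\end{chunk}

\begin{lemma}
  \label{lem:size}
  The following inequalities hold.
  \begin{enumerate}
  \item[(a)] Let $B$ be a connected algebra that is a suspension, and
    let $E$ be the space of indecomposables of the algebra $\hh(B)$. One
    has $E(x)\le2\|B\|$. If $E_i=0$ for $i<m$, where $m\ge1$, then
    $\|\BAR B\|\le x\theta_m\|B\|$.
  \item[(b)] For a degreewise finite vector space $E$ concentrated in
    positive degrees one has $\|\Sym E\|\le\Theta E(x)$.
  \item[(c)] For a morphism $C\to B$ of connected algebras, the algebra
    $B\otimes_Ck$ is connected, and
    $\|B\otimes_Ck\|\le\|B\|+\|\BAR C\|$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  (a): A suspension is a cogroup, so $\hh(B)$ is a connected
  graded-commutative Hopf algebra. Extension of scalars does not affect
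  the assertions, so we may assume that $k$ is perfect. By Borel's
  theorem \cite[Theorem~7.11]{MM}, the algebra $\hh(B)$ is then a tensor
  product of algebras of the form $k[y]$ or $k[y]/(y^q)$ with $q\ge2$.
  There are $e_n=\rank_kE_n$ factors with $y$ of degree $n$. Thus one has
  \[
    \|B\|\ge\sum_ne_n\log(1+x^n)\ge\tfrac12E(x)\,.
  \]
  Over such a factor, the Hilbert series of $\Tor(k,k)$ with respect to
  total degree is $1+t^{n+1}$ or $(1+t^{n+1})/(1-t^{qn+2})$. In either
  case its value at $x$ is at most $1/(1-x^{n+1})$. For $n\ge m$ one has
  \[
    -\log(1-x^{n+1})\le\frac{x^{n+1}}{1-x^{n+1}}
    =x\theta_n\frac{x^n}{1+x^n}\le x\theta_m\log(1+x^n)\,,
  \]
  so the second inequality follows from \eqref{eq:bar}.

  (b): The homotopy of $\Sym\Sigma k=\BAR k[y]$ is an exterior algebra on
  one generator of degree $1$, so $\|\Sym\Sigma k\|\le x$ holds. By
  induction and \eqref{eq:bar}, the algebra $\Sym\Sigma^nk$ is a
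  connected suspension with no homotopy in degrees $0<i<n$. Part (a) now
  gives $\|\Sym\Sigma^nk\|\le x^n\theta_1\cdots\theta_{n-1}\le\Theta x^n$.
  The claim follows, as $\Sym$ takes direct sums to tensor products.

  (c): The Postnikov filtration of the $C$-module $B$ has subquotients
  $\Sigma^n\hh_n(B)$, and these are sums of shifts of $\hh_0(C)=k$.
  Hence the Hilbert series of $\hh(B\otimes_Ck)$ is bounded by the
  product of those of $\hh(B)$ and $\hh(k\otimes_Ck)$.
\end{proof}

\begin{lemma}
  \label{lem:lower}
  For every surjective local homomorphism $\varphi\colon Q\to(R,\m,k)$
  and $0<x<1$ one has $\log P_\varphi(x)\le\Theta(x)D_\varphi(x)$.
\end{lemma}

\begin{proof}
  The fiber $F=R\otimes_Qk$ is a connected algebra, and
  $\ctg F\simeq L_\varphi\otimes_Rk$ holds by base change. One has
  $\|\BAR F\|=\log P_\varphi(x)$. Filter a cofibrant model of $\BAR F$
  by the powers of its augmentation ideal. The associated graded algebra
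  is $\Sym\Sigma\ctg F$. By Quillen's convergence theorem
  \cite[Section~6]{Qui}, the $n$th power of the ideal has no homotopy in
  degrees below $n$. Thus $\|\BAR F\|\le\|\Sym\Sigma\ctg F\|$ holds, and
  Lemma~\ref{lem:size}(b) applies.
\end{proof}

\begin{chunk}
  \label{koszul}
  Let $(R,\m,k)$ be complete of embedding dimension $e$, and present it
  as a quotient of a regular local ring $O$ of dimension $e$. The
  simplicial ring $K=R\otimes_Ok$ is an algebra over both $R$ and $k$,
  and its underlying $R$-complex is the Koszul complex from \ref{test}.
  In particular, one has $\hh_0(K)=k$ and $\hh_j(K)=0$ for $j>e$. Both
  test complexes of a finitely generated $R$-module are $K$-modules.
\end{chunk}

\begin{lemma}
  \label{lem:lift}
  Let $\varphi\colon Q\to(R,\m,k)$ be a surjective local homomorphism,
  with $R$ and $K$ as in \ref{koszul}. Let $u_n$ be the rank of the
  cokernel of the map
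  \[
    \Ext^n_R(L_\varphi,K)\longrightarrow\Ext^n_R(L_\varphi,k)\,.
  \]
  For $0<x<1$ one has
  $\sum_nu_nx^n\le2e\,(3\Theta/x)^e\log P_\varphi(x)$.
\end{lemma}

\begin{proof}
  Set $L=L_\varphi$ and $F=R\otimes_Qk$.

  \emph{Step 1: A sequence of algebras.} We define connected algebras
  $B_0,B_1,\ldots$, all of them suspensions, starting with $B_0=\BAR F$.
  Given $B_j$, let $E_j\subseteq\hh(\overline{B}_j)$ be the span of a
  minimal homogeneous set of algebra generators. The inclusion is realized by a
  morphism $\Sym E_j\to B_j$, which is surjective on homotopy. Set
  \[
    B'_j=B_j\otimes_{\Sym E_j}k\qquad\text{and}\qquad B_{j+1}=\BAR B'_j\,.
  \]
  The composite $\Sym E_j\to B_j\to B_j'$ factors through $k$, so the map
  $\overline B_j\to\overline{B'_j}$ is zero on homotopy. As $k$ is a
  field,
  \begin{equation}
    \label{eq:null}
    \overline B_j\longrightarrow\overline{B'_j}
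    \quad\text{is null as a morphism of $k$-modules.}
  \end{equation}
  Suspension preserves pushouts, so one has
  $B_{j+1}\simeq\BAR B_j\otimes_{\Sym\Sigma E_j}k$. Thus
  Lemma~\ref{lem:size} gives
  \[
    \|B_{j+1}\|\le\|\BAR B_j\|+\|\Sym\Sigma^2E_j\|
    \le\Theta\|B_j\|+\Theta E_j(x)\le3\Theta\|B_j\|\,,
  \]
  and therefore
  \begin{equation}
    \label{eq:E}
    E_j(x)\le2(3\Theta)^j\log P_\varphi(x)\,.
  \end{equation}

  Define $f_j\colon\BAR^{j+1}F\to B_j$ as follows: $f_0$ is the
  identity, and $f_{j+1}$ is the suspension of the composite of $f_j$
  with $B_j\to B'_j$. On cotangent spaces $f_e$ induces maps
  \begin{equation}
    \label{eq:f}
    \hh_n(L\otimes_Rk)\longrightarrow\hh_{n+e+1}(\ctg B_e)\,.
  \end{equation}
  The triangles $E_j\to\ctg B_j\to\ctg B'_j\to$ show that the kernel of
  \eqref{eq:f} has rank at most $\sum_{j<e}\rank_k(E_j)_{n+j+1}$.

  \emph{Step 2: A tower of functors.} Let
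  $K=K_e\to\cdots\to K_1\to K_0=k$ be the Postnikov tower of $K$. For $C$
  in $\mathcal C$, view $K_j\otimes_kC$ as an $R$-algebra, and hence as a
  $Q$-algebra, through the first factor. Define a pointed space
  \[
    \Phi_j(C)=\fib\bigl(\Map_Q(R,K_j\otimes_kC)\longrightarrow
    \Map_Q(R,K_j)\bigr)\,,
  \]
  where $\Map_Q$ denotes the space of $Q$-algebra maps and the base points
  are the structure maps. The space $\Phi_j(k)$ is contractible, and one has
  $\Phi_0\simeq\Map_{\mathcal C}(F,-)$.

  For $j\ge1$ the map $K_j\to K_{j-1}$ is a square-zero extension of
  $k$-algebras by $I_j=\Sigma^j\hh_j(K)$; see
  \cite[Lemma~2.2.1.1]{TV}. Hence $K_j\times_{K_{j-1}}K_j$, with its first
  projection and the diagonal section, is the trivial square-zero extension
  $K_j\oplus I_j$. Tensor this over $k$ with $C$, and pull it back along
  $R\to K_j\otimes_kC$. One gets an equivalence of augmented $R$-algebras
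  \[
    R\times_{K_{j-1}\otimes_kC}(K_j\otimes_kC)\simeq R\oplus(I_j\otimes_kC)\,,
  \]
  which is natural in $C$; on the right, $R$ acts through $I_j$. Thus the
  fiber of the map
  $\Map_Q(R,K_j\otimes_kC)\to\Map_Q(R,K_{j-1}\otimes_kC)$ over the base
  point is the space of $Q$-linear derivations from $R$ to $I_j\otimes_kC$.
  Comparing with the case $C=k$ one gets a natural fiber sequence
  \begin{equation}
    \label{eq:tower}
    \Psi_j(C)\longrightarrow\Phi_j(C)\longrightarrow\Phi_{j-1}(C)\,,
  \end{equation}
  where $\Psi_j(C)$ is the space of $R$-module maps
  $L\to I_j\otimes_k\overline C$. The point is that $\Psi_j(C)$ depends only
  on the $k$-module $\overline C$.

  \emph{Step 3: Lifting.} We claim that for $0\le j\le e$ the natural
  transformation
  \[
    f_j^*\colon\Map_{\mathcal C}(B_j,-)\longrightarrow
    \Map_{\mathcal C}(\BAR^{j+1}F,-)\simeq\Omega^{j+1}\Phi_0
  \]
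  factors, up to homotopy, through $\Omega^{j+1}\Phi_j$. All these functors
  send the zero object $k$ to a contractible space, so transformations
  between them are automatically pointed and can be looped.

  The claim is trivial for $j=0$. Assume it for some $j<e$. By Yoneda's
  lemma, the factorization is given by a class
  $\xi\in\pi_{j+1}\Phi_j(B_j)$. From \eqref{eq:tower} one has an exact
  sequence of pointed sets, natural in $C$,
  \[
    \pi_{j+1}\Phi_{j+1}(C)\longrightarrow\pi_{j+1}\Phi_j(C)
    \longrightarrow\pi_j\Psi_{j+1}(C)\,.
  \]
  By \eqref{eq:null} the map
  $\pi_j\Psi_{j+1}(B_j)\to\pi_j\Psi_{j+1}(B'_j)$ is zero. Hence the image of
  $\xi$ in $\pi_{j+1}\Phi_j(B'_j)$ lifts to $\pi_{j+1}\Phi_{j+1}(B'_j)$. In
  other words, the composite
  \[
    \Map_{\mathcal C}(B'_j,-)\longrightarrow\Map_{\mathcal C}(B_j,-)
    \longrightarrow\Omega^{j+1}\Phi_0
  \]
  factors through $\Omega^{j+1}\Phi_{j+1}$. Applying $\Omega$ one gets the
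  claim for $j+1$.

  \emph{Step 4: Conclusion.} Evaluate the factorization for $j=e$ at the
  trivial extension $C=k\oplus\Sigma^{n+e+1}k$. The algebra $K_j\otimes_kC$
  is the trivial extension of $K_j$ by $\Sigma^{n+e+1}K_j$, so one has
  $\pi_{e+1}\Phi_j(C)\cong\Ext^n_R(L,K_j)$, compatibly with the maps in the
  tower. Thus the $k$-linear dual of \eqref{eq:f} factors through
  $\Ext^n_R(L,K)\to\Ext^n_R(L,k)$. By Step~1 this implies
  $u_n\le\sum_{j<e}\rank_k(E_j)_{n+j+1}$, and \eqref{eq:E} yields
  \[
    \sum_nu_nx^n\le\sum_{j<e}x^{-j-1}E_j(x)
    \le2e\,(3\Theta/x)^e\log P_\varphi(x)\,.\qedhere
  \]
\end{proof}

\begin{proposition}
  \label{prp:cot}
  Let $\varphi\colon Q\to(R,\m,k)$ be a surjective local homomorphism,
  with $R$ complete of embedding dimension $e$. Let $W$ be a test complex
  of a nonzero finitely generated $R$-module. Set
  $c=\sup\{i\mid\hh_i(W)\ne0\}$ and
  $H=\sum_n\length\hh_n(L_\varphi\lotimes_RW)\,t^n$. For $0<x<1$ one has
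  \[
    \Theta^{-1}\log P_\varphi(x)\le D_\varphi(x)\le
    x^{-c}H(x)+2e\,(3\Theta/x)^e\log P_\varphi(x)\,.
  \]
\end{proposition}

\begin{proof}
  The first inequality is Lemma~\ref{lem:lower}. For the second, fix $n$
  and set $s=\rank_k\DD_n(R/Q;k)-u_n$, with $u_n$ as in
  Lemma~\ref{lem:lift}. By that lemma it suffices to prove $s\le H_{n+c}$.

  Choose $s$ classes in $\Ext^n_R(L_\varphi,K)$ whose images in
  $\Ext^n_R(L_\varphi,k)$ are linearly independent. They define a morphism
  of $K$-modules $g\colon L_\varphi\otimes_RK\to\Sigma^nK^s$ such that
  $\hh_n(g\otimes_Kk)$ is surjective. Since $\hh_c(W)$ is the top homology
  of $W$ and a vector space over $\hh_0(K)=k$, there is a morphism of
  $K$-modules $\Sigma^ck\to W$ that is injective in homology. Tensoring it
  over $K$ with $g$, one gets a commutative square
  \[
    \begin{array}{ccc}
      \hh_n(L_\varphi\otimes_Rk)&\longrightarrow&k^s\\[2pt]
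      \big\downarrow&&\big\downarrow\\[2pt]
      \hh_{n+c}(L_\varphi\otimes_RW)&\longrightarrow&\hh_c(W)^s
    \end{array}
  \]
  in which the top map is surjective and the right-hand map is injective.
  Hence the module in the lower left corner has length at least $s$.
\end{proof}

\section{Cotangent homology}
\label{sec:main}
\noindent
We now combine the three previous sections. The local statement comes
first, and the first theorem of the Introduction follows from it by
localization.

\begin{theorem}
  \label{thm:local}
  Let $\varphi\colon Q\to(R,\m,k)$ be a local homomorphism of finite flat
  dimension that is not complete intersection at $\m$. Let $\varphi'$ be the
  surjection in a Cohen factorization of $\varphi$, and let $1/\rho$ be the
  radius of convergence of $P_{\varphi'}$. One has $\rho>1$, and for every
  finitely generated $R$-module $N\ne0$ there is an integer $s$ such that
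  each of the inequalities
  \[
    \length\DD_n(R/Q;N)\ge\frac{\rho^n}{n^s}\qquad\text{and}\qquad
    \length\DD^n(R/Q;N)\ge\frac{\rho^n}{n^s}
  \]
  holds for infinitely many $n$.
\end{theorem}

\begin{proof}
  Set $r=1/\rho$. By \ref{cohen} and Proposition~\ref{prp:fiber} one has
  $0<r<1$. Consider one of the two inequalities, and let $W$ be the
  corresponding test complex of the $\widehat R$-module $\widehat N$. As an
  $R$-complex it is quasi-isomorphic to the test complex of $N$.

  Let $Q\to Q'\to\widehat R$ be the Cohen factorization. By flat base change,
  the complex $L_{\widehat R/R}\lotimes_{\widehat R}k$ is acyclic. Likewise,
  $L_{Q'/Q}\lotimes_{Q'}k$ is computed on the closed fiber of $Q\to Q'$,
  which is a regular local ring containing a field, so it has no homology in
  degrees above $1$. Since $\hh(W)$ has finite length, the transitivity
  triangles of $Q\to R\to\widehat R$ and $Q\to Q'\to\widehat R$ yield
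  \begin{equation}
    \label{eq:cohen}
    \hh_n(L_\varphi\lotimes_RW)\cong
    \hh_n(L_{\varphi'}\lotimes_{\widehat R}W)\qquad\text{for }n\gg0\,.
  \end{equation}

  Apply \ref{setup} to $A=\widehat R$ and $W$. As $\varphi'$ is surjective,
  $L_{\varphi'}$ has a minimal free resolution $X$, and
  $\beta(X)=D_{\varphi'}$ holds. Set $H=h(X)$ and $d=d(r)$, and let
  $s\ge d+2$. Assume that the inequality under consideration fails for all
  $n\gg0$. By \ref{test} and \eqref{eq:cohen} one then has
  $H_n=O(\rho^n/n^s)$, whence
  \begin{equation}
    \label{eq:finite}
    \sum_{n\ge1}n^dH_nr^n<\infty\,.
  \end{equation}
  In particular, $H(r)$ is finite. So is $\Theta(r)$, because $r<1$.
  Proposition~\ref{prp:cot} therefore provides a constant $\gamma>0$ with
  \[
    \gamma^{-1}\log P_{\varphi'}(x)\le D_{\varphi'}(x)\le
    \gamma\,(1+\log P_{\varphi'}(x))\qquad\text{for }r/2\le x<r\,.
  \]
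  By Proposition~\ref{prp:fiber}, the series $D_{\varphi'}$ converges on
  $[0,r)$ and satisfies $D_{\varphi'}(x)\to\infty$ and
  $(r-x)D_{\varphi'}(x)\to0$ as $x\to r$. Now Theorem~\ref{thm:log}
  contradicts \eqref{eq:finite}.
\end{proof}

\begin{theorem}
  \label{thm:global}
  Let $\varphi\colon Q\to R$ be locally of finite flat dimension and $N$ a
  finitely generated $R$-module. Assume that one of the following
  conditions holds:
  \begin{enumerate}
  \item $\DD_n(R/Q;N)=0$ for $n\gg0$.
  \item $\varphi$ is essentially of finite type, and $\DD^n(R/Q;N)=0$ for
    $n\gg0$.
  \end{enumerate}
  Then $\varphi$ is complete intersection at every prime in $\Supp N$. If
  $\Supp N=\Spec R$, then $\DD_n(R/Q;-)=0$ holds for all $n\ge2$.
\end{theorem}

\begin{proof}
  Andr\'e--Quillen homology commutes with localization. In case (2) so does
  cohomology, because $L_\varphi$ then has degreewise finitely generated
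  homology. For $\fp\in\Supp N$ apply Theorem~\ref{thm:local} to
  $Q_{\varphi^{-1}(\fp)}\to R_\fp$ and $N_\fp$. The last claim follows from
  \ref{cohen}.
\end{proof}

\begin{remark}
  Here are two instances with $N=R$. A scheme of finite type over a regular
  noetherian base is a local complete intersection if and only if its
  cotangent complex has only finitely many nonzero homology sheaves. And if
  $I$ is an ideal of finite projective dimension in a local ring $Q$, then
  the cotangent complex of $Q\to Q/I$ is quasi-isomorphic to
  $\Sigma(I/I^2)$ if and only if $I$ is generated by a regular sequence.

  Theorem~\ref{thm:local} does not bound the gaps between the degrees in
  which $\DD_n(R/Q;N)$ is nonzero, and we leave open whether they are
  bounded.
\end{remark}

In characteristic zero Lemma~\ref{lem:lift} is not needed, and the argument
applies to all exterior powers of the cotangent complex. Up to shifts, these
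are the summands in the Hodge decomposition of derived Hochschild homology.

\begin{porism}
  Let $\varphi\colon Q\to(R,\m,k)$ be a surjective homomorphism of local
  $\mathbb Q$-algebras that has finite flat dimension and is not complete
  intersection. For every $j\ge1$ and every finitely generated $R$-module
  $N\ne0$, each of the modules $\Tor^R_n(\bigwedge^jL_\varphi,N)$ and
  $\Ext_R^n(\bigwedge^jL_\varphi,N)$ is nonzero for infinitely many $n$.
\end{porism}

\begin{proof}
  Let $E$ be the space of indecomposables of $\hh(\BAR F)$. In
  characteristic zero this Hopf algebra is free graded-commutative on $E$, so
  one has $\BAR F\simeq\Sym E$ and $xD_\varphi(x)=E(x)$. By
  Lemmas~\ref{lem:size}(a) and \ref{lem:lower} and
  Proposition~\ref{prp:fiber}, one has $D_\varphi(x)\to\infty$ and
  $D_\varphi(x)=O(-\log(r-x))$ as $x\to r$, where $r<1$ is the radius of
  convergence of $P_\varphi$.

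  Let $X$ be a minimal free resolution of $L_\varphi$. The minimal complex
  $\bigwedge^jX$ is the image of the antisymmetrizer on $X^{\otimes j}$. The
  graded trace of an $m$-cycle on $(k\otimes_RX)^{\otimes m}$, evaluated at
  $x<r$, has absolute value at most $D_\varphi(x^m)$. For $m\ge2$ this is at
  most $D_\varphi(r^2)<\infty$. Hence $\beta(\bigwedge^jX)(x)$ is asymptotic
  to $D_\varphi(x)^j/j!$ as $x\to r$, and Corollary~\ref{cor:log} applies.
\end{proof}

\section{Examples}
\noindent
The first example shows that the rate $\rho$ in Theorem~\ref{thm:local} is
optimal and that the factor $n^{-s}$ cannot be dropped. The other two concern
the hypotheses.

\begin{example}
  \label{exa:1}
  Let $k$ be a field of characteristic zero and $e\ge2$ an integer. Set
  $Q=k[[y_1,\ldots,y_e]]$ and $R=Q/(y_1,\ldots,y_e)^2$. The Poincar\'e series
  of $k$ over $R$ is $1/(1-et)$, so one has $\rho=e$. The homotopy Lie algebra
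  $\mathfrak g$ of $R$ is free on $e$ generators of degree $1$, and by Witt's
  formula the numbers $\varepsilon_n=\rank_k\mathfrak g^n$ satisfy
  $\varepsilon_n=e^n/n+O(e^{n/2})$.

  The minimal free resolution $X$ of $L_{R/k}$ has rank $\varepsilon_{n+1}$
  in degree $n$. As $\m^2=0$, its differential is determined by maps
  $X_{n+1}/\m X_{n+1}\to\m X_n$. These are dual to the brackets
  $\mathfrak g^1\otimes_k\mathfrak g^{n+1}\to\mathfrak g^{n+2}$, so they are
  injective. For $n\ge2$ one has $\DD_n(R/Q;R)\cong\hh_n(X)$, and hence
  \[
    \length\DD_n(R/Q;R)=e\,\varepsilon_{n+1}-\varepsilon_{n+2}
    =\frac{e^{n+2}}{(n+1)(n+2)}+O(e^{n/2})\,.
  \]
  Notice that the homology of $X$ is asymptotically negligible compared to
  its ranks.
\end{example}

\begin{example}
  Let $R$ be as in Example~\ref{exa:1} and set $M=k$ and $r=1/e$. The
  Poincar\'e series $P$ of $M$ satisfies $P(x)\to\infty$ and $(r-x)P(x)=r$,
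  yet $\Tor^R_n(M,R)=0$ holds for $n\ge1$. Thus, in Corollary~\ref{cor:log}
  it is not enough to assume that $(r-x)P(x)$ is bounded.
\end{example}

\begin{example}
  Let $k$ be a field and $Q=k[y]/(y^2)$. The transitivity triangle of
  $k[y]\to Q\to k$ shows that $\DD_n(k/Q;k)=0$ holds for $n\ge3$, but the map
  $Q\to k$ is not complete intersection. Hence Theorem~\ref{thm:global} fails
  without the assumption of finite flat dimension.
\end{example}

\end{document}
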